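\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\title{Simple Length Spectra and Poisson Point Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the lengths of the simple closed geodesics on a typical hyperbolic surface, of any fixed genus and number of cusps, have Poisson statistics: the empirical law of successive normalized gaps converges, in measure on moduli space, to that of independent exponential variables. As an application, we obtain the joint statistics of the bodies and souls of super Markov numbers with generic initial $\lambda$-lengths.
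\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Recent work of G. Musiker \cite{Mus} introduced the super Markov numbers $M_{p/q}+\hat M_{p/q}\epsilon$, which are super $\lambda$-lengths of arcs on a once-punctured torus, and asked how their souls $\hat M_{p/q}$ are ordered. Behind this is the older question of how the Markov numbers themselves are arranged on the real line. The numbers $3M_{p/q}$ are the traces of the simple closed geodesics on the modular torus. So this is the first case of the problem of describing the \emph{simple length spectrum} $l_1\le l_2\le\cdots$ of a hyperbolic surface.

Two aspects of that problem have been studied closely. One is growth. For the torus it was found by Zagier \cite{Zag} and McShane--Rivin \cite{MR}, and Risager \cite{Ris} recently improved the error term for Markov numbers. For genus $g$ with $n$ cusps, Mirzakhani \cite{Mir} proved that the number of $l_j\le L$ is asymptotic to a multiple of $L^d$, where $d=6g-6+2n$. Eskin--Mirzakhani--Mohammadi \cite{EMM} obtained a power saving for closed surfaces. The other aspect is exact coincidence, the subject of the Uniqueness Conjecture for Markov numbers. McShane--Parlier \cite{MP} showed that a generic surface has no repeated simple lengths, and Doan--Li--Nguyen \cite{DLN} bounded the multiplicities on every once-punctured torus. Between these two extremes lies the distance from one length to the next. To our knowledge, no limit law for it was known in any genus.

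We determine this law for all $g$ and $n$. Let $\Delta_j=d\cdot j\,(l_{j+1}-l_j)/l_j$, which is the $j$th gap divided by the local mean gap. Our main result (Theorem \ref{thm:main}) implies that for every $s\ge0$,
\begin{equation}\label{eq:gaps}
\frac{\#\{j:\ l_j\le L,\ \Delta_j>s\}}{\#\{j:\ l_j\le L\}}\longrightarrow e^{-s}\qquad(L\to\infty)
\end{equation}
in measure on moduli space. Moreover, successive gaps are asymptotically independent of each other and of the directions of the geodesics. The same holds for the curves of any one topological type. The topology is fixed here, in contrast to the Poisson limit of Mirzakhani--Petri \cite{MPe} for short geodesics in large genus. Convergence in measure says nothing about a prescribed surface, and the case of the integer Markov numbers remains open.

In train track coordinates, \eqref{eq:gaps} concerns the values of a homogeneous function at lattice points. It is therefore an analogue of the Berry--Tabor conjecture \cite{BT}. For flat two-dimensional tori, the results of Sarnak \cite{Sar} and Eskin--Margulis--Mozes \cite{EMMoz} give the pair correlation but not the gaps. Sinai \cite{Sin} and Major \cite{Maj} obtained a full Poisson law, but for random domains with infinitely many parameters. We have only $d$ parameters. In addition, outside the case $d=2$, no usable arithmetic description is known of the lattice points that represent connected curves.

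The proof has two parts. First, the length function is linear to infinite order near almost every lamination. We use this to bound all correlation functions of the multicurve spectrum from above, and upper bounds pass to subsets. Second, a small change of the metric moves each length with its own velocity. This makes any limit of the local spectrum a stationary gas of free particles. We show that such a gas is Poisson as soon as it has bounded correlations and a deterministic density.

Section \ref{sec:prelim} collects the background we need. In Section \ref{sec:spectra}, we study the length function and state the main theorem, which is proved in Section \ref{sec:proof}. Open problems appear in Section \ref{sec:open}, and we return to super Markov numbers in Section \ref{sec:super}.

\section{Preliminaries}\label{sec:prelim}

Let $\Sigma$ be an oriented surface of genus $g$ with $n$ punctures, where $d=6g-6+2n\ge2$. Let $\cT$ be its Teichm\"uller space of complete finite-area hyperbolic metrics. We regard $\cT$ as an open subset of $\R^d$ via Fenchel--Nielsen coordinates, so that Weil--Petersson volume is Lebesgue measure. The symbol $\nabla$ denotes the gradient in $X\in\cT$.

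Let $\ML$ be the space of compactly supported measured laminations, $\mu$ its Thurston measure, and $[u]\in\PML$ the projective class of $u$. A \emph{multicurve} is a disjoint union of essential simple closed curves with positive integer weights. The length of $u\in\ML$ in the metric $X$ is $\ell_u(X)$.

We fix a closed cube $K\subset\cT$ throughout. Implied constants may depend on $\Sigma$ and $K$, and on parameters that are written as subscripts or declared fixed. We put $e(x)=e^{2\pi ix}$.

\begin{prop}[{\cite[Chapters 1--3]{PH}}]\label{prop:tracks}
The space $\ML$ is covered by the cones of weights $V(\tau)$ of finitely many complete trivalent train tracks $\tau$, with the following properties.
\begin{enumerate}
\item Each $V(\tau)$ is a full-dimensional rational polyhedral cone in $\R^d$, embedded in $\ML$. Its multicurves are its nonzero points in $\Z^d$, and $\mu$ restricts to a multiple of Lebesgue measure.
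\item Train paths lift to uniform quasi-geodesics in $\mathbb H^2$. Two lifts of closed train paths that part at a switch do not meet again, and they tend to different ideal points.
\item The Thurston form
\[
\langle v,w\rangle=\frac12\sum_{\mathrm{switches}}\big(v(e_R)w(e_L)-v(e_L)w(e_R)\big)
\]
is nondegenerate. Here $e_L$ and $e_R$ are the left and right branches that part at the switch.
\end{enumerate}
\end{prop}

\begin{theorem}\label{thm:lengths}
The length functions have the following properties.
\begin{enumerate}
\item \textup{(Kerckhoff \cite{Ker})} Each $\ell_u$ is real analytic, and $u\mapsto\ell_u$ is continuous from $\ML$ to $C^\infty(\cT)$.
\item \textup{(Thurston \cite[Theorem 5.1]{Thu})} For each $X$, the map $[u]\mapsto\nabla\log\ell_u(X)$ is a homeomorphism from $\PML$ onto the boundary of a convex neighborhood of the origin.
\item \textup{(Wolpert \cite{Wol})} Let $P$ be the suitably normalized Weil--Petersson Poisson tensor. For multicurves $v,w$ we have $P(\nabla\ell_v,\nabla\ell_w)=\sum\cos\vartheta$. The sum is over crossings, with multiplicity, and $\vartheta$ is the counter-clockwise angle from $v$ to $w$.
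\end{enumerate}
\end{theorem}

The proof of (1) is the same with or without cusps. Lengths extend holomorphically to quasi-Fuchsian space with positive real part, and so they form a normal family.

\begin{definition}
A set $\cS$ of multicurves is \emph{equidistributed} if, for some $c>0$, the measures $L^{-d}\sum_{v\in\cS}\delta_{v/L}$ converge vaguely to $c\mu$ as $L\to\infty$. For $A\subset\PML$, we then set
\[
\nu_X(A)=c\,\mu\{u:\ [u]\in A,\ \ell_u(X)\le1\}.
\]
\end{definition}

The measures $\nu_X$ with $X\in K$ have no atoms and are uniformly comparable. The number $N(X,L)$ of $v\in\cS$ with $\ell_v(X)\le L$ satisfies $N(X,L)\sim\nu_X(\PML)L^d$.

\begin{theorem}[Mirzakhani \cite{Mir}]\label{thm:mir}
The mapping class group orbit of any multicurve is equidistributed. Hence so is the set of all simple closed curves, which is a finite union of orbits.
\end{theorem}

\begin{example}
For the once-punctured torus, $d=2$ and $\ML=\R^2/\pm1$. The simple closed curves are the primitive integer vectors, that is, the slopes $p/q$.
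\end{example}

\section{Application to Simple Length Spectra}\label{sec:spectra}

\subsection{Geometric Approach to Simple Lengths}

Let $\mathcal R$ be the compact set of $u\in\ML$ such that $\ell_u(X)\in[\frac12,3]$ for some $X\in K$. For $\gamma>0$, set
\[
G_\gamma(\tau)=\{u\in V(\tau)\cap\mathcal R:\ |a\cdot u|\ge\gamma|a|^{-d}\text{ for all nonzero }a\in\Z^d\}.
\]
This is a compact subset of the interior of $V(\tau)$. Its complement in $V(\tau)\cap\mathcal R$ has measure $\ll\gamma\sum|a|^{-d-1}\ll\gamma$. Let $G_\gamma$ be the disjoint union of the $G_\gamma(\tau)$, so that each of its points comes with a chart. We call $u$ \emph{Diophantine} if a positive multiple of it lies in some $G_\gamma$.

The next two propositions are quantitative forms of known phenomena. The flatness of the length function goes back to Thurston \cite{Thu} and McShane--Rivin \cite{MR}, and sharp results for the torus are in \cite{DLN}. The count of train paths in the proof follows an idea of Birman--Series \cite{BS}. The map $D_u$ is essentially the shear coordinate system of \cite{Thu,Bon}, which is symplectic by \cite{SB}. We give proofs because we need uniform estimates, with cusps allowed.

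\begin{prop}\label{prop:flat}
For each Diophantine $u\in V(\tau)$, there is a smooth map $D_u\colon K\to\R^d$, depending only on the ray of $u$, with the following properties.
\begin{enumerate}
\item We have $D_u\cdot u=\ell_u$ and $1\ll|D_u|\ll1$, with constants independent of $u$.
\item For fixed $\gamma$, the map $u\mapsto D_u$ is continuous from $G_\gamma$ to $C^2(K)$. For $u\in G_\gamma$, for $h$ small in terms of $\gamma$, and for every $A>0$,
\begin{equation}\label{eq:flat}
\|\ell_{u+h}-D_u\cdot(u+h)\|_{C^2(K)}\ll_{\gamma,A}|h|^A.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Take a lifted bi-infinite train path with a marked branch. Project the two ends of that branch to the geodesic with the same ideal endpoints, and let $f$ be the signed distance between the projections. The sum of $f$ over the branches of a closed train path is the length of its geodesic. Suppose that two paths agree for $H$ branches on both sides of the marked one. By Proposition \ref{prop:tracks}(2), their geodesics are $O(e^{-cH})$-close near that branch, so their values of $f$ differ by $O(e^{-cH})$. Here $c>0$ is uniform on $K$.

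For each train path $p$ with $2H+1$ branches, mark the middle branch, choose a bi-infinite extension, and let $f_p$ be its value of $f$. Let $n_p(v)$ be the number of times the multicurve $v$ runs over $p$. Then
\begin{equation}\label{eq:birkhoff}
\ell_v=\sum_pf_p\,n_p(v)+O(e^{-cH}|v|).
\end{equation}

Thicken each branch to a band whose width is its weight. The strands following $p$ fill an intersection of $2H+1$ intervals in the middle band. The endpoints of these intervals are integer linear forms in $v$ with coefficients $O(H)$. Fix a large constant $C_0$, and remove from $V(\tau)$ all hyperplanes $a\cdot v=0$ with $a\in\Z^d$ and $0<|a|\le C_0H$. Call the remaining components \emph{chambers of order $H$}. On such a chamber, each $n_p$ is a linear form of norm $O(H)$. At most $O(H^d)$ of these forms are nonzero, since disjoint intervals in a band have different left endpoints.

Let $D^H$ be the linear form $\sum f_pn_p$ on the chamber of order $H$ containing $u$. By homogeneity and continuity, \eqref{eq:birkhoff} holds at all real points of this chamber. If $p$ has $2H+3$ branches, let $p'$ be obtained by removing the two end branches. Then
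\[
|D^{H+1}-D^H|=\Big|\sum_p(f_p-f_{p'})n_p\Big|\ll H^{d+1}e^{-cH}.
\]
So $D_u=\lim D^H$ exists and is uniformly bounded. We have $D_u\cdot u=\ell_u\gg|u|$, which proves (1).

If $u\in G_\gamma$ and $|h|<\gamma(C_0H)^{-d-1}$, then $u$ and $u+h$ lie in the same chamber of order $H$. Taking $H$ as large as possible gives \eqref{eq:flat} in the $C^0$ norm.

For a unit vector $a$, let $q_r=(\ell_{u+ra}-\ell_u)/r$. We have $\|q_r-q_{r/2}\|_{C^0}\ll_{\gamma,A}r^A$ for every $A$. By Theorem \ref{thm:lengths}(1), also $\|q_r\|_{C^k}\ll_kr^{-1}$. The interpolation inequality $\|F\|_{C^k}^2\ll_k\|F\|_{C^0}\|F\|_{C^{2k}}$ shows that $q_{2^{-j}}\to D_u\cdot a$ in every $C^k$ norm, uniformly on $G_\gamma$. This gives smoothness in $X$ and continuity in $u$. A second application of the interpolation inequality gives \eqref{eq:flat}.
\end{proof}

\begin{example}
On the modular torus, the slopes $\frac12$, $\frac23$, $\frac35$ have Markov numbers $5$, $29$, $433$. Their lengths are approximately $5.407152$, $8.931552$, $14.338699$. Thus length is already additive here up to an error of about $5\cdot10^{-6}$.
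\end{example}

\begin{prop}\label{prop:diffeo}
For Diophantine $u$ and $X\in K$, the derivative $D_u'(X)$ is invertible.
\end{prop}

\begin{proof}
Let $v$ and $w$ be multicurves in the same chamber of order $H$. The sum defining $\langle v,w\rangle$ assigns $\pm\frac12$ to each end of each maximal common segment of a lift of $v$ and a lift of $w$, modulo deck transformations. The sign is positive when $w$ leaves the segment on the left. The two ends have equal signs if the lifts have linked endpoints, and opposite signs otherwise. Hence $\langle v,w\rangle$ is a sum of signs over the crossings of the geodesics. There are $O(|v||w|)$ crossings.

The common segment at a crossing has at least $2H$ branches. Otherwise, extend it along $w$ by one branch at each end. This path is also traversed by $v$, because each $n_p$ is either positive or identically zero on a chamber. Then $v$ would cross itself.

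It follows that the crossing angle is within $O(e^{-cH})$ of $0$ when the sign is positive, and of $\pi$ when it is negative. Theorem \ref{thm:lengths}(3) now gives
\[
P(\nabla\ell_v,\nabla\ell_w)=\langle v,w\rangle+O(e^{-cH}|v||w|).
\]
This extends to the real points of the chamber. Take $v\in\{u,u+ra\}$ and $w\in\{u,u+rb\}$ with $r=H^{-d-2}$. Form the mixed difference, divide by $r^2$, and let $H\to\infty$. By \eqref{eq:flat}, we obtain
\[
P\big(\nabla(D_u\cdot a),\nabla(D_u\cdot b)\big)=\langle a,b\rangle\qquad(a,b\in\R^d).
\]
The right side is nondegenerate, so $a\mapsto\nabla(D_u\cdot a)$ is injective.
\end{proof}

Following Thurston, we call $T_u(X)=D_u'(X)^{-1}D_u(X)$ the \emph{stretch vector} of $u$. It spans the only direction in which $X$ can move without turning $D_u(X)$. By compactness, $(D_u')^{-1}$ and $T_u$ are continuous and bounded on $G_\gamma\times K$.

\begin{prop}\label{prop:transverse}
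For almost every $X\in K$, the set of pairs of Diophantine points $(u,u')$ for which $T_u(X)$ and $T_{u'}(X)$ are parallel has measure zero.
\end{prop}

\begin{proof}
Write $\Phi(w)=\nabla\log\ell_w(X)$, so that the image of $\Phi$ is a convex sphere. We first show that for almost every $X$, no nonempty open set $O\subset\PML$ is mapped into a hyperplane.

Choose $d+1$ curves whose images under $\Phi$ are affinely independent at some point of $\cT$. Attracting fixed points of pseudo-Anosov maps are dense in $\PML$, so some mapping class moves all these curves into $O$. For the moved curves, the determinant of the vectors $(1,\nabla\log\ell)$ is an analytic function on $\cT$ which is not identically zero. It is therefore nonzero almost everywhere. It suffices to let $O$ run through a countable basis.

Fix such an $X$, and let $u$ be Diophantine. By Propositions \ref{prop:flat} and \ref{prop:diffeo}, $\Phi$ is differentiable at $u$ with rank $d-1$, and $\Phi(u+h)\cdot T_u=1+O(|h|^2)$. Any supporting hyperplane at $\Phi(u)$ is parallel to the image of the derivative. So it is the hyperplane $\{\xi:\xi\cdot T_u=1\}$. In particular, each line through the origin contains at most two values of $T_u$.

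Suppose that $T_u=T$ on a set of positive measure. Then $\Phi$ maps this set into a single face of the convex sphere. At a density point, the derivative of $\Phi$ is tangent to that face, so the face has dimension $d-1$. The preimage of its relative interior is open in $\PML$, contrary to the choice of $X$. Fubini's theorem finishes the proof.
\end{proof}

\subsection{Probabilistic Approach to Simple Lengths}

Let $\cS$ be equidistributed. For $X\in\cT$, list its elements as $v_1,v_2,\dots$ so that their lengths satisfy $l_1\le l_2\le\cdots$. Set
\[
\Delta_j=d\cdot j\,\frac{l_{j+1}-l_j}{l_j},\qquad\bar\nu_X=\frac{\nu_X}{\nu_X(\PML)}.
\]

\begin{theorem}\label{thm:main}
Let $\cS$ be the set of simple closed curves on $\Sigma$, or the mapping class group orbit of a multicurve, or any other equidistributed set. Let $r\ge1$, and let $F$ be a bounded continuous function on $[0,\infty)^r\times\PML^{r+1}$. Then as $L\to\infty$, the average
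\[
\frac1{N(X,L)}\sum_{j\le N(X,L)}F\big(\Delta_j,\dots,\Delta_{j+r-1};[v_j],\dots,[v_{j+r}]\big)
\]
converges to
\[
\int F(s_1,\dots,s_r;\theta_0,\dots,\theta_r)\prod_{i=1}^re^{-s_i}ds_i\prod_{i=0}^rd\bar\nu_X(\theta_i)
\]
in measure on every compact subset of $\cT$.
\end{theorem}

Moduli space has finite volume, so \eqref{eq:gaps} follows. The proof occupies the next section, where it is divided into four lemmas.

\begin{remark}
Some surfaces must be excluded, since symmetries force multiplicities. On the other hand, convergence in measure gives convergence almost everywhere along a sequence of values of $L$. Hence for almost every $X$, the gaps $\Delta_j$ are dense in $[0,\infty)$.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $\cS$. Let $X$ and $t$ be independent and uniformly distributed on $K$ and $[1,2]$. We magnify the spectrum near $Lt$ by setting
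\[
x_v=L^{d-1}(\ell_v(X)-Lt),\qquad\Pi_L=\sum_{v\in\cS}\delta_{(x_v,[v])}.
\]
We will compare $\Pi_L$ with the Poisson process on $\R\times\PML$ of intensity
\[
\Lambda_{X,t}=(d\cdot t^{d-1})\,\mathrm{Leb}\otimes\nu_X.
\]
Call a multicurve $v$ \emph{$\gamma$-regular} if, for some $\tau$, it lies in $V(\tau)$ and within distance $\sqrt d$ of $L\cdot G_\gamma(\tau)$. We begin with the first two moments.

\begin{lemma}\label{lem:moments}
Fix $R,\gamma>0$ and let $L\to\infty$.
\begin{enumerate}
\item For continuous $h$ with compact support, we have, boundedly in $X\in K$,
\[
\int_1^2\sum_{v\in\cS}h(t,x_v,[v])\,dt\longrightarrow\int_1^2\!\int h\,d\Lambda_{X,t}\,dt.
\]
\item The expected number of $v$ with $|x_v|\le R$ that are not $\gamma$-regular is $O(R\gamma)+o(1)$, with an implied constant independent of $R$ and $\gamma$.
\item Let $\mathcal C\subset K\times[1,2]\times(\R\times\PML)^2$ be compact, with fibers $\mathcal C_{X,t}$. The expected number of ordered pairs of distinct $\gamma$-regular points of $\Pi_L$ in $\mathcal C_{X,t}$ is at most $\E\,\Lambda_{X,t}^{\otimes2}(\mathcal C_{X,t})+o(1)$.
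\end{enumerate}
\end{lemma}

\begin{proof}
For (1), substitute $t=\ell_{v/L}(X)-L^{-d}x$ in each term and use equidistribution.

For (2), the unit cube centered at an irregular $v\in V(\tau)$ misses $L\cdot G_\gamma(\tau)$. Comparing volumes, there are $O(\gamma L^d+L^{d-1})$ irregular multicurves in the relevant range. Each satisfies $|x_v|\le R$ with probability at most $2RL^{-d}$.

For (3), first let $h(X,t,x,\theta,x',\theta')$ be continuous, with compact support disjoint from $\{\theta=\theta'\}$. Define
\[
J_L(u,u')=L^{2d}\iint h\big(X,t,L^d(\ell_u(X)-t),[u],L^d(\ell_{u'}(X)-t),[u']\big)\,dX\,dt.
\]
If $[u]\ne[u']$, then $\nabla\ell_u\ne\nabla\ell_{u'}$ by Theorem \ref{thm:lengths}(2). So $(X,t)\mapsto(\ell_u-t,\ell_{u'}-t)$ is a submersion, and it varies continuously in $C^1$ with $(u,u')$. By a local change of variables, $J_L$ converges uniformly to a continuous function $J$, and the supports stay in a fixed compact set. Hence
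\[
L^{-2d}\sum_{v,w\in\cS}J_L(v/L,w/L)\qquad\text{and}\qquad c^2\iint J_L\,d\mu\,d\mu
\]
have the same limit. The first expression is the integral over $(X,t)$ of the sum of $h$ over pairs. The second tends to $\iiint h\,d\Lambda_{X,t}^{\otimes2}\,dX\,dt$, as one sees by integrating over $u,u'$ in polar coordinates. Majorizing by such functions $h$ proves (3) away from the diagonal.

It remains to bound the pairs with $|x_v|,|x_w|\le R$ whose directions are close. Fix a small $r>0$. Let $v$ be regular, say $|v-Lu|\le\sqrt d$ with $u\in G_\gamma(\tau)$. If $[w]$ is close enough to $[v]$ and $L$ is large, then $w\in V(\tau)$ and $1\le|w-v|\le rL$. By \eqref{eq:flat} with $A=2$,
\[
\|\ell_w-\ell_v-D_u\cdot(w-v)\|_{C^2(K)}\ll_\gamma r|w-v|.
\]
So $(\ell_w-\ell_v)/|w-v|$ is bounded in $C^2$, and its gradient is bounded below by Proposition \ref{prop:diffeo}. Therefore $|\ell_w-\ell_v|\le2RL^{1-d}$ only on a set of $X$ of measure $\ll_\gamma RL^{1-d}/|w-v|$. The expected number of such pairs is
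\[
\ll_\gamma L^d\cdot RL^{-d}\sum_{\substack{a\in\Z^d\\0<|a|\le rL}}\frac{RL^{1-d}}{|a|}\ll R^2r^{d-1}.
\]
This tends to $0$ with $r$.
\end{proof}

Higher moments will be estimated by Poisson summation. The next lemma shows that the nonzero frequencies usually do not contribute.

Fix $m\ge1$ and $\gamma,\eta>0$. We say that $u_1,\dots,u_m\in G_\gamma$ are \emph{transverse} at $X$ if the lines $\R T_{u_j}(X)$ make pairwise angles of at least $\eta$. Given $Q\geq 1$, we say that they \emph{resonate} at $X$ if there are $\xi_j\in\R$ and $k_j\in\Z^d$, with the $k_j$ not all zero, such that
\begin{equation}\label{eq:res}
\sum_{j=1}^m\xi_j=0,\qquad|\xi_j|\le Q,\qquad|k_j-\xi_jL^{d-1}D_{u_j}(X)|\le Q/L.
\end{equation}

\begin{lemma}\label{lem:res}
There is $\beta=\beta(m,d)>0$ with the following property. If $Q=L^\beta$, then the set of $X\in K$ at which $u_1,\dots,u_m$ are transverse and resonate has measure $O_{m,\gamma,\eta}(1/Q)$.
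\end{lemma}

\begin{proof}
Write $D_j=D_{u_j}$. We may assume that $L$ is large, that $m\ge2$, and by symmetry that $k_1\ne0$. Let $B$ be a large integer, to be chosen in terms of $m$ and $d$. Put
\[
\beta=\frac1{4dB^m},\qquad Z_r=Q^{B^r}\quad(1\le r\le m),
\]
so that $Z_m^d=L^{1/4}$. We will eliminate $u_2,\dots,u_m$ by differencing over a parallelepiped, as in \cite{Gow}.

\emph{Step 1: Linearization.} Divide $K$ into equal cubes of side $\asymp L^{1/2-d}$, and discard those containing no point of transversality. In each remaining cube, choose such a point $X_0$. Let $T_j=T_{u_j}(X_0)$, let $P_j$ be the orthogonal projection onto $D_j(X_0)^\perp$, and set
\begin{gather*}
\widetilde D_j(X)=D_j(X_0)+P_jD_j'(X_0)(X-X_0),\\
y_j(k)=\frac{k\cdot D_j(X_0)}{L^{d-1}|D_j(X_0)|^2},\qquad z_j(k,X)=L\big(k-y_j(k)L^{d-1}\widetilde D_j(X)\big).
\end{gather*}
Both $y_j$ and $z_j$ are linear in $k$. The kernel of $P_jD_j'(X_0)$ is $\R T_j$, so $z_j(k,X)$ is unchanged when $X$ moves along $T_j$. For $r\ne1$, transversality gives
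\begin{equation}\label{eq:shear}
|z_1(k,X+L^{-d}\sigma T_r)-z_1(k,X)|\asymp|\sigma\,y_1(k)|.
\end{equation}

On the cube, the directions of $D_j(X)$ and $\widetilde D_j(X)$ differ by $O(L^{1-2d})$. So \eqref{eq:res} implies $y_j(k_j)=\xi_j+O(1/L)$ and $|z_j(k_j,X)|\ll Q$. Thus, for a suitable constant $C_1$,
\begin{equation}\label{eq:res2}
k_j\in\mathcal K_j(X):=\{k\in\Z^d:\ |y_j(k)|,|z_j(k,X)|\le C_1Q\},\qquad\sum_jy_j(k_j)=O(1/L).
\end{equation}

\emph{Step 2: Typical points.} For $0<Y\le C_1Q$ and $1\le Z\le L^{1/4}$, let $n_j(X;Y,Z)$ count the nonzero $k\in\Z^d$ with $|y_j(k)|\le Y$ and $|z_j(k,X)|\le Z$. Such a $k$ satisfies $|k|\ll YL^{d-1}$ and lies within $O(Z/L)$ of the line $\R D_j(X)$. The map $D_j$ is a local diffeomorphism with uniform bounds, so the direction of $D_j(X)$ has bounded density. Integrating over all the remaining cubes, we get
\[
\int n_j(X;Y,Z)\,dX\ll\sum_{0<|k|\ll YL^{d-1}}\Big(\frac Z{L|k|}\Big)^{d-1}\ll YZ^{d-1}.
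\]
Call $X$ \emph{typical} if $\#\mathcal K_j(X)\le Q^{d+1}$ for all $j$, and $n_1(X;Z_r^{-d},Z_r)=0$ for all $r$. By Markov's inequality, the other points have measure $O(1/Q)$. It remains to show that the typical resonant points have density at most $1/Q$ in each cube. Suppose that this fails for some cube.

\emph{Step 3: A parallelepiped.} Order each set $y_j(\mathcal K_j(X))$ increasingly, and apply the pigeonhole principle to the positions of the $y_j(k_j)$ for $j\ge2$. This gives a set $E$ of typical points, of density at least $Q^{-1-(d+1)m}$, on which
\begin{equation}\label{eq:web}
y_1(k(X))+\sum_{j=2}^mg_j(X)=O(1/L),\qquad0\ne k(X)\in\mathcal K_1(X).
\end{equation}
Here $g_j(X)$ is the element of $y_j(\mathcal K_j(X))$ in a fixed position, so $g_j$ is invariant along $T_j$.

Suppose that $E'$ has density $\delta$ in a cube, and that $|w|/\delta$ is small compared with the side. Comparing the volumes of $O(1/\delta)$ translates shows that $E'\cap(E'-iw)$ has density $\gg\delta^2$ for some $1\le i\ll1/\delta$. Apply this successively for $r=2,\dots,m$, with $w=L^{-d}Z_{r-1}^{d+2}T_r$. All the densities that occur exceed $Q^{-b}$, where $b$ depends only on $m$ and $d$.

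Choose $B\ge b+d+5$. We obtain a point $X$ and numbers $\sigma_r$ with
\[
Z_{r-1}^{d+2}\le\sigma_r\le Z_r/Q^2
\]
such that $X_\omega=X+L^{-d}\sum_{r\in\omega}\sigma_rT_r$ lies in $E$ for every $\omega\subset\{2,\dots,m\}$. The translations are small enough because $Z_m\le L^{1/8}$.

\emph{Step 4: Descent.} For $1\le r\le m$, put
\[
a_r=\sum_{\omega\subset\{2,\dots,r\}}(-1)^{|\omega|}k(X_\omega)\in\Z^d.
\]
By \eqref{eq:shear}, $|z_1(a_r,X)|\ll Q(1+\sigma_2+\dots+\sigma_r)$, and hence $|z_1(a_r,X)|\le Z_r$. In the alternating sum of \eqref{eq:web} over all $\omega$, every $g_j$ cancels. So $y_1(a_m)=O(1/L)$, and $a_m=0$ because $X$ is typical.

Now suppose that $a_r=0$ with $r\ge2$. Then $a_{r-1}$ equals the corresponding sum over the opposite face, which is based at $X_{\{r\}}$. Thus both $z_1(a_{r-1},X)$ and $z_1(a_{r-1},X_{\{r\}})$ have norm at most $Z_{r-1}$. By \eqref{eq:shear},
\[
|y_1(a_{r-1})|\ll Z_{r-1}/\sigma_r\le Z_{r-1}^{-d-1}.
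\]
Since $X$ is typical, $a_{r-1}=0$. We arrive at $k(X)=a_1=0$, which contradicts \eqref{eq:web}.
\end{proof}

Let $t'$ be an independent copy of $t$, and define $\Pi_L'$ using $(X,t')$. By Lemma \ref{lem:moments}(1), the laws of $(X,t,t',\Pi_L,\Pi_L')$ are tight for the vague topology. Let $(X,t,t',\Pi,\Pi')$ be a limit in law along some sequence $L\to\infty$. We regard $\Pi\sqcup\Pi'$ as one process on $\R\times(\PML\sqcup\PML)$, and we put $\Lambda=\Lambda_{X,t}\sqcup\Lambda_{X,t'}$. Recall that the $m$th \emph{factorial moment measure} of a point process is the mean of the counting measure on ordered $m$-tuples of distinct points.

\begin{lemma}\label{lem:upper}
There is a constant $C$ such that, conditionally on almost every value of $(X,t,t')$, the $m$th factorial moment measure of $\Pi\sqcup\Pi'$ is at most $(C\Lambda)^{\otimes m}$ for every $m$.
\end{lemma}

\begin{proof}
Fix open intervals $I_1,\dots,I_m\subset[-R,R]$ and $J\subset[1,2]$, and open sets $A_1,\dots,A_m\subset\PML$. Let $M$ count the $m$-tuples of distinct points of $\Pi_L$ in $\prod_j(I_j\times A_j)$. We claim that for every $\alpha>0$ there are events $\mathcal E_L$, of probability at least $1-\alpha$ for large $L$, such that
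\begin{equation}\label{eq:claim}
\int_J1_{\mathcal E_L}M\,dt\le C^m|J|\prod_j|I_j|\,\nu_X(\overline{A_j})+o(1)
\end{equation}
uniformly in $X$. Here $C$ depends only on $\Sigma$, $K$ and $\cS$.

The claim implies the lemma. Given $X$, the two windows are independent, so their bounds \eqref{eq:claim} multiply. We may then integrate over any open cube of $X$'s. The number of tuples in an open box is lower semicontinuous. Truncate this number at a level $M_0$, and let first $L\to\infty$, then $\alpha\to0$, and then $M_0\to\infty$. This bounds the moment measures of the limit, jointly with $(X,t,t')$, on every open box with null boundary. Covering compact sets by such boxes gives the inequality of measures.

\emph{The events.} Take $Q$ from Lemma \ref{lem:res}, and put $\rho=Q^{-1/(dm+1)}$. Choose a maximal $\rho$-separated subset of each $G_\gamma(\tau)$, and call its elements \emph{net points}. Assign to each $\gamma$-regular $v$ a net point $u(v)$ with $|v/L-u(v)|\le2\rho$. Let $\mathcal E_L$ be the event that the following three conditions hold.
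\begin{itemize}
\item Every $v\in\cS$ with $|x_v|\le R$ is $\gamma$-regular.
\item For any two distinct such $v,w$, the points $u(v),u(w)$ are transverse at $X$.
\item No $m$-tuple of net points is both transverse and resonant at $X$.
\end{itemize}

The first condition fails with probability $O(R\gamma)+o(1)$, so we begin by choosing $\gamma$ small. For the second, consider the triples $(X,[u],[u'])$ with $u,u'\in G_\gamma$ whose stretch lines make an angle of at most $\eta$. They form a compact set, whose measure tends to $0$ with $\eta$ by Proposition \ref{prop:transverse}. Lemma \ref{lem:moments}(3), applied to small compact neighborhoods of this set, shows that the second condition fails with small probability once $\eta$ is small. The third fails with probability $O(\rho^{-dm}/Q)=o(1)$, by Lemma \ref{lem:res}.

\emph{The estimate.} Fix nonnegative Schwartz functions $\psi$ on $\R^d$ and $\phi$ on $\R$ that are at least $1$ on the ball of radius $2$, and whose Fourier transforms are supported in the unit ball. For an interval $I$ with midpoint $x_I$, let $\phi_I(x)=\phi((x-x_I)/|I|)$. For a net point $u$, set
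\[
F_{u,I}(t)=\sum_{v\in\Z^d}\psi\Big(\frac{v-Lu}{\rho L}\Big)\,\phi_I\big(L^{d-1}(D_u\cdot v-Lt)\big).
\]
Since $\rho$ is a fixed negative power of $L$, \eqref{eq:flat} gives $\ell_v=D_{u(v)}\cdot v+O(L^{-d})$. So for large $L$, the function $F_{u,I}(t)$ bounds the number of $v\in\cS$ with $u(v)=u$ and $x_v\in I$.

Poisson summation gives a finite decomposition $F_{u,I}=\sum_{k\in\Z^d}F_{u,I}^k$, where
\[
F_{u,I}^k(t)=(\rho L)^d\int\hat\phi_I(\xi)\,\hat\psi\big(\rho L(k-\xi L^{d-1}D_u)\big)\,e\big(Lu\cdot(\xi L^{d-1}D_u-k)-\xi L^dt\big)\,d\xi.
\]
For large $L$, the integral $\int_\R\prod_jF_{u_j,I_j}^{k_j}\,dt$ therefore vanishes unless \eqref{eq:res} has a solution $(\xi_j)$. For a nonresonant tuple, only the term with all $k_j=0$ survives. That term is nonnegative, so
\begin{equation}\label{eq:zero}
\int_J1_{\mathcal E_L}M\,dt\le\int_\R\prod_{j=1}^m\Big(\sum_{u_j}F_{u_j,I_j}^0(t)\Big)dt.
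\end{equation}
Here $u_j$ runs over the net points with $[u_j]$ within $o(1)$ of $A_j$. We may also require $\ell_{u_1}(X)$ to be within $o(1)$ of $J$.

The function $F^0_{u,I}$ is obtained from $F_{u,I}$ by replacing the sum over $v$ with an integral. Hence Proposition \ref{prop:flat}(1) gives, for large $L$,
\[
F_{u,I}^0(t)\ll|I|\rho^{d-1}\Big(1+\frac{|t-\ell_u|}\rho\Big)^{-2},\qquad\int_\R F_{u,I}^0\,dt\ll|I|\rho^d.
\]
These constants, and those below, are independent of $m,\gamma,\eta$ and $I$. The balls of radius $\rho/2$ around the net points of one chart are disjoint. So for $s\ge\rho$, the number of $u_j$ with $\ell_{u_j}$ in a given interval of length $s$ is $\ll s\rho^{-d}(\nu_X(\overline{A_j})+o(1))$.

Summing dyadically in $|t-\ell_{u_j}|$, the $j$th factor of \eqref{eq:zero} is $\ll|I_j|\nu_X(\overline{A_j})+o(1)$ for every $t$. The integral of the first factor is $\ll|J||I_1|\nu_X(\overline{A_1})+o(1)$. This proves \eqref{eq:claim}.
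\end{proof}

Our last lemma turns upper bounds into an exact law. It belongs to the study of Davidson's problem on stationary line processes. Kallenberg \cite{Kal1} showed that such processes are mixtures of Poisson processes under regularity assumptions on their conditional intensities. His lattice counterexample \cite{Kal2} shows that some assumption of this kind is needed. We give a direct proof under the hypotheses available to us.

\begin{lemma}\label{lem:gas}
Let $\nu$ be a finite measure on a compact metric space $\Theta$. Let $V\colon\Theta\to\R^d$ be continuous, and assume that $V_*\nu$ has no atoms. Put $\Lambda=\mathrm{Leb}\otimes\nu$. Suppose that a point process $\Xi$ on $\R\times\Theta$ has the following properties.
\begin{enumerate}
\item Its law is invariant under $S_{a,s}(x,\theta)=(x-a-V(\theta)\cdot s,\theta)$ for all $a\in\R$ and $s\in\R^d$.
\item For some $C$ and all $m$, its $m$th factorial moment measure is at most $(C\Lambda)^{\otimes m}$.
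\item We have $2^{-j}\Xi([0,2^j]\times A)\to\nu(A)$ almost surely, for each $A$ in a family that is dense in the measure algebra of $\nu$.
\end{enumerate}
Then $\Xi$ is the Poisson process of intensity $\Lambda$.
\end{lemma}

\begin{proof}
By (2), the convergence in (3) holds in $L^1$ for every Borel set $A$. Fix $A$. Let $g$ be a function of the restriction of $\Xi$ to a bounded part of $\R\times A^c$, with $|g|\le1$. Let $\phi$ be a bounded, compactly supported function on $\R$ with $\int\phi=0$. We claim that
\begin{equation}\label{eq:zero-mean}
\E\Big[g(\Xi)\sum_{(x,\theta)\in\Xi,\ \theta\in A}\phi(x)\Big]=0.
\end{equation}

For large $N$, define $G(a,s)=1_{[0,N]}(a)\,g(S_{a,s}\Xi)$ and
\[
\Psi(x,\theta)=N^{-d}\int_{[0,N]^d}\int_\R G(a,s)\,\phi(x-a-V(\theta)\cdot s)\,da\,ds.
\]
By (1), the left side of \eqref{eq:zero-mean} equals $N^{-1}\E\sum_{(x,\theta)\in\Xi,\,\theta\in A}\Psi(x,\theta)$. The function $\Psi$ is bounded by $\|\phi\|_1$. For a suitable $C_1$, it is supported in $|x|\le C_1N$, and it is determined by the restriction of $\Xi$ to $\Omega=[-C_1N,C_1N]\times A^c$.

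We first show that $\Psi$ is small on average, whatever the configuration. Define $U_r\colon L^2([0,1]^d)\to L^2(\nu)$ by $U_rh(\theta)=\int h(s)e(-rV(\theta)\cdot s)\,ds$. The kernel of $U_rU_r^*$ is bounded by $1$. As $|r|\to\infty$, it tends to $0$ wherever $V(\theta)\ne V(\theta')$, which is almost everywhere. Hence $\|U_r\|$ is bounded and tends to $0$. Since $\hat\phi$ is bounded and continuous with $\hat\phi(0)=0$,
\[
\delta_N:=\sup_\xi|\hat\phi(\xi)|^2\|U_{N\xi}\|^2\longrightarrow0.
\]
The Fourier transform of $\Psi$ in $x$ is $\hat\phi(\xi)\,U_{N\xi}\big(s\mapsto\hat G(\xi,Ns)\big)$. So Plancherel's theorem gives $\int|\Psi|^2d\Lambda\le\delta_NN$. For fixed $\alpha>0$, the set $\mathcal B\subset\R\times A$ on which $|\Psi|>\alpha$ therefore satisfies $\Lambda(\mathcal B)\le\delta_NN/\alpha^2$.

The set $\mathcal B$ depends on $\Xi|_\Omega$, and we handle this dependence by a union bound. Let $p=\lceil\alpha N\rceil$. Suppose that $\Xi(\Omega)=q$ and $\Xi(\mathcal B)\ge p$. Then $\Xi$ contains at least $q!\,p!$ tuples $(z_1,\dots,z_q,w_1,\dots,w_p)$ of distinct points such that the $z_i$ lie in $\Omega$ and the $w_i$ lie in the set $\mathcal B$ determined by $\{z_1,\dots,z_q\}$. By (2),
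\[
\mathbb P\big(\Xi(\mathcal B)\ge p\big)\le\sum_{q\ge0}\frac{(C\Lambda(\Omega))^q}{q!}\cdot\frac{(C\delta_NN/\alpha^2)^p}{p!}\le e^{O(N)}\Big(\frac{eC\delta_N}{\alpha^3}\Big)^p\longrightarrow0.
\]
The number of points with $|x|\le C_1N$ has $L^2$ norm $O(N)$. So the left side of \eqref{eq:zero-mean} is $O(\alpha)+o(1)$ as $N\to\infty$. This proves the claim.

Now take $\phi=1_I-2^{-j}|I|\,1_{[0,2^j]}$ for a bounded interval $I$, and let $j\to\infty$. We get $\E[g\,\Xi(I\times A)]=\Lambda(I\times A)\,\E g$. By truncation and induction,
\[
\E\prod_{j=1}^m\Xi(I_j\times A_j)=\prod_{j=1}^m\Lambda(I_j\times A_j)
\]
whenever the $A_j$ are disjoint. Thus the $m$th factorial moment measure equals $\Lambda^{\otimes m}$ off the diagonals $\theta_i=\theta_j$. These diagonals are null by (2). Finally, a Poisson process is determined by its factorial moment measures.
\end{proof}

With these four lemmas in hand, we can complete the argument.

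\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:mir}, it suffices to treat an equidistributed $\cS$, and we may work on one cube $K$. We apply Lemma \ref{lem:gas} to $\Xi=\Pi\sqcup\Pi'$, conditionally on $(X,t,t')$. The velocity is $V([u])=t\nabla\log\ell_u(X)$ on the first copy of $\PML$, and $V([u])=t'\nabla\log\ell_u(X)$ on the second. Its law has no atoms by Theorem \ref{thm:lengths}(2). Hypothesis (2) is Lemma \ref{lem:upper}.

For hypothesis (1), replace $(X,t,t')$ by $(X-L^{-d}s,\,t+L^{-d}a,\,t'+L^{-d}a)$. This changes its law by $o(1)$ in total variation. It moves each $x_v$ in a bounded window by $-a-V([v])\cdot s+o(1)$. So the limit is invariant under $S_{a,s}$, jointly with $(X,t,t')$. Almost every conditional law is then invariant for rational $(a,s)$, and hence for all $(a,s)$.

For hypothesis (3), let $A\subset\PML$ be closed with null boundary, and let $W\ge1$. Let $Y_L=\Pi_L([0,W]\times A)$, let $Y_L^\gamma$ be the contribution of $\gamma$-regular points, and put $y=\Lambda_{X,t}([0,W]\times A)$. Expanding the square and using the three parts of Lemma \ref{lem:moments} gives
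\[
\limsup_L\E(Y_L^\gamma-y)^2\ll W+\gamma W^2,\qquad\limsup_L\mathbb P(Y_L\ne Y_L^\gamma)\ll\gamma W.
\]
Apply Chebyshev's inequality, pass to the limit, and let $\gamma\to0$. We find that $|\Pi([0,W]\times A)-y|>W^{3/4}$ has probability $O(W^{-1/2})$, and likewise for $\Pi'$. The Borel--Cantelli lemma along $W=2^j$ gives (3) for a countable dense family of sets $A$.

Thus, given $(X,t,t')$, the processes $\Pi$ and $\Pi'$ are independent and Poisson. Every subsequential limit has this law, so the whole family converges.

Let $Y(X,t,\Pi)$ be a bounded function that is continuous almost surely for the limit law, and put $\bar Y(X)=\E[Y(X,t,\Pi)\mid X]$. Writing the square of the integral over $t$ as an integral over $(t,t')$, the independence just proved gives
\begin{equation}\label{eq:quenched}
\int_K\Big|\int_1^2Y(X,t,\Pi_L)\,dt-\bar Y(X)\Big|^2dX\longrightarrow0.
\end{equation}
The variables $\Pi_L([0,1]\times\PML)$ converge in law, and by Lemma \ref{lem:moments}(1) their means converge to the mean of the limit. So they are uniformly integrable. By truncation, the convergence in \eqref{eq:quenched} holds in $L^1(K)$ under the weaker bound $|Y|\ll\Pi([0,1]\times\PML)$.

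The limit in the theorem is a probability measure, so we may assume that $F$ has compact support. Let $\varrho=d\cdot t^{d-1}\nu_X(\PML)$. Let $Y$ be the sum, over the points of $\Pi$ with $0\le x<1$, of $F$ evaluated at $\varrho$ times the next $r$ gaps and at the $r+1$ corresponding marks. Since $\Pi$ is Poisson,
\[
\bar Y(X)=(2^d-1)\,\nu_X(\PML)\,I_X(F),
\]
where $I_X(F)$ is the integral in the theorem. On the other hand, the condition $0\le x_{v_j}<1$ defines an interval of $t$ of length $L^{-d}$, and $j\sim\nu_X(\PML)l_j^d$. Hence, for each $X$,
\[
\int_1^2Y(X,t,\Pi_L)\,dt=L^{-d}\sum_{L<l_j\le2L}F\big(\Delta_j,\dots,\Delta_{j+r-1};[v_j],\dots,[v_{j+r}]\big)+o(1).
\]
This proves the theorem for the range $(L,2L]$. Now add the ranges $(2^{-i}L,2^{1-i}L]$ for $1\le i\le i_0$. The remaining lengths form a proportion $O(2^{-di_0})$ of those up to $L$, and we let $i_0\to\infty$.
\end{proof}

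\section{Open questions related to simple length spectra}\label{sec:open}

Our proof gives no rate of convergence, and for this reason it yields only convergence in measure. We expect more.

\begin{conj}
For the set of simple closed curves, the convergence in Theorem \ref{thm:main} holds for almost every $X$.
\end{conj}

\begin{question}
Let $m_1\le m_2\le\cdots$ be the largest entries of the Markov triples. Do the numbers $2j\log(m_{j+1}/m_j)/\log m_j$ have an exponential limit law?
\end{question}

\begin{question}
Does Theorem \ref{thm:main} extend to the mapping class group orbit of a curve with self-intersections, once curves with identical length functions are counted only once?
\end{question}

\section{Applications to Super Markov Numbers}\label{sec:super}

We now return to the once-punctured torus, with the cyclically oriented triangulations of \cite{HPZ,Mus}. Let the initial $\lambda$-lengths be real numbers $x,y,z>0$. Let $\epsilon$ be the product of the two $\mu$-invariants, so that $\epsilon^2=0$. The super $\lambda$-lengths $\lambda(v)=M(v)+\hat M(v)\epsilon$ are indexed by primitive vectors up to sign. The choice $x=y=z=1$ gives the super Markov numbers.

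The super Ptolemy relation $zz'=x^2+y^2+\epsilon xy$ preserves the quantity
\[
\kappa=\frac{x^2+y^2+z^2+\epsilon(xy+yz+zx)}{xyz}.
\]
For Farey neighbors $u,v$, it can therefore be written as
\begin{equation}\label{eq:vieta}
\lambda(u+v)+\lambda(v-u)+\epsilon\big(\lambda(u)+\lambda(v)\big)=\kappa\,\lambda(u)\lambda(v).
\end{equation}
The body of $\kappa\lambda(v)$ is the trace $t_v=2\cosh(\ell_v(X)/2)$, where $(x:y:z)\mapsto X$ is the classical parametrization of $\cT$. We first show that the normalized soul is asymptotically a function of the slope.

\begin{prop}\label{prop:soul}
Fix $x,y,z>0$. For almost every $\theta\in\PML$, the ratio $\hat M(v)/(M(v)\log M(v))$ has a limit $\varphi(\theta)$ as $[v]\to\theta$.
\end{prop}

\begin{proof}
Write $\kappa\lambda(v)=t_v(1+f_v\epsilon)$, so that $f_v-\hat M(v)/M(v)$ is constant. Choose a Farey triangle with the least sum of traces. Consider the cone of slopes beyond one of its edges. Take the ends of this edge as a basis, and let $|v|$ be the sum of the coordinates. Repeated subdivision produces all Farey pairs $(u,v)$ in this cone, and we order each pair so that $|u|\le|v|$.

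The body of \eqref{eq:vieta} is $t_{u+v}+t_{v-u}=t_ut_v$. By minimality, $t_{u+v}\ge t_ut_v/2$ for the first pair. This inequality implies $t_{u+v}>\max(t_u,t_v)$, and so it passes to all later pairs. Put $E(u,v)=f_{u+v}-f_u-f_v$. The soul of \eqref{eq:vieta} reads
\[
t_{u+v}E(u,v)=t_{v-u}\big(2f_u+E(u,v-u)\big)-t_u-t_v.
\]
For every pair but the first, we have $t_{u+v}\ge t_u^2t_{v-u}/4$ and $t_v>t_u$. Hence
\begin{equation}\label{eq:defect}
|E(u,v)|\le4t_u^{-2}\big(2|f_u|+|E(u,v-u)|\big)+4t_u^{-1}.
\end{equation}
Here $4t_u^{-2}\le q$ for a fixed $q<1$, and $t_u$ grows exponentially with $|u|$.

We show by induction that $|E|\le C$ for a large constant $C$. If this holds on all pairs preceding $(u,v)$, then $|f_u|\le2C|u|$. For all but finitely many $u$, we have $16|u|t_u^{-2}\le(1-q)/2$. For the remaining $u$, the value $f_u$ is bounded independently of $C$. So \eqref{eq:defect} gives $|E(u,v)|\le(1+q)C/2+O(1)\le C$. Applying \eqref{eq:defect} once more gives $E(u,v)=O(e^{-c|u|})$.

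Let $h_{u,v}$ be the linear function that agrees with $f$ at $u$ and $v$. For primitive $w=au+bv$ with $a,b\ge0$, we have $|f_w-h_{u,v}(w)|\le C(a+b)\le C|w|/|u|$. One subdivision changes $h_{u,v}$ by a linear function of norm $O(|v|e^{-c|u|})$. For almost every $\theta$, the nested pairs around $\theta$ eventually satisfy $|v|\le|u|^2$, so these changes are summable. Hence $f_w/|w|$ converges as $[w]\to\theta$. Finally, $(\log M(w))/|w|$ has a positive limit, by continuity of length.
\end{proof}

\begin{corollary}
List the super $\lambda$-lengths as $M_j+\hat M_j\epsilon$ with $M_1\le M_2\le\cdots$, and set
\[
\Delta_j^*=\frac{2j\log(M_{j+1}/M_j)}{\log M_j},\qquad s_j=\frac{\hat M_j}{M_j\log M_j}.
\]
Fix $r\ge1$, and choose $j$ uniformly among the indices with $2\le M_j\le e^L$. As $L\to\infty$, the joint law of $\Delta_j^*,\dots,\Delta_{j+r-1}^*,s_j,\dots,s_{j+r}$ converges weakly, locally in measure in $(x,y,z)\in\R_{>0}^3$, to that of $2r+1$ independent variables. The first $r$ are exponential with mean $1$, and the others have law $\varphi_*\bar\nu_X$.
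\end{corollary}

\begin{proof}
Since $M_j$ is a constant multiple of $\cosh(l_j/2)$, we have $\Delta_j^*=(1+o(1))\Delta_j$. The cutoffs $M_j\le e^L$ and $l_j\le2L$ differ by $o(L^2)$ indices. By Theorem \ref{thm:main}, every sequence $L\to\infty$ has a subsequence along which the empirical law of gaps and slopes converges weakly for almost every $X$. For each such $X$, apply Proposition \ref{prop:soul} and the extended continuous mapping theorem.
\end{proof}

\end{document}
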